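\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Wc}{\mathcal{W}}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inom}{in}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{prop}[theorem]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{\bf Definition}
\newtheorem{rem}[theorem]{\bf Remark}
\newtheorem{ex}[theorem]{\bf Example}
\numberwithin{equation}{section}

\title{The Curvature of Tropical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in residue characteristic zero a tropical variety is never negatively curved along a cell of codimension two. For every Euclidean metric, the link of such a cell contains a cycle of length less than $2\pi$, or it is a positive combination of cycles of length exactly $2\pi$. This fails in every positive characteristic. We deduce it from a Hodge index theorem for complex surfaces in which the coefficients of a divisor lie in a Euclidean building or in a two-dimensional CAT(0) complex.
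\end{abstract}

\maketitle

\section{Introduction}

Tropicalization attaches to a subvariety $Z$ of an algebraic torus a weighted polyhedral complex $\Trop(Z)$ of the same dimension; see \cite{MS} for an introduction. A basic problem of the subject is to decide which complexes arise in this way.

For graded ideals in generic coordinates and with constant coefficients, R\"omer and Schmitz showed that the tropical variety is, as a set, a skeleton of one fixed fan \cite{RS1}; see \cite{RS2,KMM} for its multiplicities and initial ideals. In special coordinates many more shapes appear, and few restrictions are known that apply to all of them. A tropical variety is pure \cite{BG}, balanced, and connected through codimension one \cite{MS,MY}. In codimension two it satisfies a form of the Hodge index theorem \cite{Hu1,BH,Ca}. For surfaces in a product of projective spaces, the Hodge index theorem is the only restriction on the homology class, up to a rational factor \cite{HHMWW}. One may ask whether the same holds for tropical surfaces, at least after passing to limits. All the restrictions just listed hold in every characteristic. Finer obstructions come from algebraic matroids \cite{Yu} and from Mn\"ev's theorem \cite{KP}, but they rely on exact incidences.

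We prove a further general restriction, which is metric in nature and holds only in characteristic zero. Let $\tau$ be a cell of codimension two and choose a scalar product on its normal space. The link of $\tau$ is a metric graph whose edge lengths are the dihedral angles at $\tau$. Each edge has a \emph{density}, which is the multiplicity of the corresponding facet measured in Euclidean units (see Definition \ref{fandef}). The following result is restated in Corollary \ref{maincor}.

\begin{theorem}\label{introA}
Let $Z$ be a subvariety of a torus over an algebraically closed valued field of residue characteristic zero. The valuation may be trivial. Let $\tau$ be a cell of codimension two of $\Trop(Z)$. Then, for every scalar product, one of the following holds.
\begin{enumerate}
\item The link of $\tau$ contains a cycle of length less than $2\pi$.
\item The density function on the link of $\tau$ is a positive linear combination of indicator functions of cycles of length $2\pi$.
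\end{enumerate}
In particular, the link always contains a cycle of length at most $2\pi$.
\end{theorem}

The cone over a metric graph is nonpositively curved exactly when all cycles have length at least $2\pi$. So transversally to $\tau$, a tropical variety either has some positive curvature or is intrinsically a sum of flat planes. The constant $2\pi$ is sharp. The theorem does not follow from the restrictions listed above, because it fails in every positive residue characteristic. The obstruction is also stable: a fan which violates it is not even a limit of multiples of classes of irreducible surfaces (Theorem \ref{limit}).

The source of Theorem \ref{introA} is a nonlinear form of the Hodge index theorem, restated in Theorem \ref{hodge}.

\begin{theorem}\label{introB}
Let $Y$ be a smooth complex projective surface, $\sum D_i$ a simple normal crossing divisor on $Y$, and $H=\sum a_iD_i$ a nef divisor with real coefficients $a_i>0$. Let $X$ be a Euclidean building, or a locally finite piecewise Euclidean CAT(0) complex of dimension at most two. Then all points $y_i\in X$ satisfy
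$$\inf_{y\in X}\ \sum_i a_i\,(H\cdot D_i)\,d(y_i,y)^2\ \le\ \sum_{i<j}a_ia_j\,(D_i\cdot D_j)\,d(y_i,y_j)^2 .$$
\end{theorem}

For $X=\R$ this is the classical theorem for divisors supported on $\sum D_i$. For other $X$ it restricts configurations of curves, independently of their genera and of the surface. For example, suppose the dual graph has valences $k_i\ge2$ and no cycle with fewer than $g\ge5$ edges. Then some component has $D_i^2\le-k_i\cos(2\pi/g)$ (Proposition \ref{girth}). For $k$-regular graphs of large girth the classical theorem allows self-intersections near $-2\sqrt{k-1}$.

Inequalities of the shape above are known as nonlinear spectral gaps; see Wang \cite{Wa}, Gromov \cite{Gr} and Izeki--Nayatani \cite{IN}. These works also contain the reduction to tangent cones which we use, and \cite{IN} shows that buildings can behave worse than Hilbert space. Our proof uses the Bochner formula of Siu and Sampson \cite{Si,Sa} for harmonic maps into buildings. It rests on the regularity theory of Gromov and Schoen \cite{GS}, as extended by Breiner, Dees and Mese \cite{BDM}. Daskalopoulos and Mese \cite{DM} apply this formula to equivariant maps of infinite energy on open surfaces. We use it instead to compare the Dirichlet problems for two K\"ahler metrics. The closest results in algebraic geometry are the inequalities for arrangements of Langer \cite{La}, Panov \cite{Pa} and de Borbon--Panov \cite{dBP}; Example \ref{lines} recovers one of them.

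The sections are arranged as follows. Section 2 fixes notation for fans and for CAT(0) cones. Section 3 contains the energy estimate for harmonic maps. Theorem \ref{introB} is proved in Section 4 and Theorem \ref{introA} in Section 5. Section 6 treats generic tropical varieties, linear spaces and configurations of curves.

\section{Basic Concepts and Notation}

Varieties are irreducible and CAT(0) spaces are complete. We refer to \cite{MS} for tropical geometry and to \cite{BrH} for metric geometry. Euclidean buildings are meant in the sense of \cite{KL} and need not be locally finite. A \emph{cycle} in a metric graph is an embedded circle, and the \emph{girth} is the infimum of the lengths of the cycles.

\begin{defn}\label{fandef}
Let $N$ be a lattice, and fix a scalar product $(\cdot,\cdot)$ on $N_\R$. A \emph{tropical fan surface} is a pure two-dimensional fan $F$ of pointed rational cones in $N_\R$, with positive multiplicities $\mult(\sigma)$ on the maximal cones which satisfy the balancing condition.

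Its \emph{link} $\Gamma(F)$ is its intersection with the unit sphere, with the path metric. A maximal cone $\sigma$ gives an edge whose length is its angle $\theta_\sigma\in(0,\pi)$. The \emph{density} $\nu_\sigma$ of this edge is $\mult(\sigma)$ times the covolume of the lattice $N\cap\operatorname{span}\sigma$.

We say that $F$ satisfies the \emph{curvature condition} if $\Gamma(F)$ has girth less than $2\pi$, or if $\nu$ is a positive linear combination of indicator functions of cycles of length $2\pi$.
\end{defn}

The link and the density function do not change when $F$ is subdivided. If $\tau$ is a cell of codimension two of a tropical variety, then the star of $\tau$, modulo the directions parallel to $\tau$, is a tropical fan surface. Its link is the link of $\tau$ in Theorem \ref{introA}.

For a metric graph $\Gamma$, possibly disconnected, let $C(\Gamma)$ be the Euclidean cone over $\Gamma$. Its points are written $s\eta$ with $s\ge0$ and $\eta\in\Gamma$. We put $|s\eta|=s$ and
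$$\langle s\eta,s'\eta'\rangle=ss'\cos\min\{d_\Gamma(\eta,\eta'),\pi\},\qquad d(x,x')^2=|x|^2+|x'|^2-2\langle x,x'\rangle .$$
The cone is CAT(0) if and only if $\Gamma$ has girth at least $2\pi$ \cite[II.3.14]{BrH}. The cone over an edge of length less than $\pi$ is then a convex flat sector, in which points can be added and $\langle\cdot,\cdot\rangle$ is bilinear. Let $y_i\in C(\Gamma)$ and $m_i\ge0$ with $\sum m_i>0$. Minimizing along each ray gives
\begin{equation}\label{var}
\inf_y\sum m_i\,d(y_i,y)^2=\sum m_i|y_i|^2-\frac{\beta^2}{\sum m_i},\qquad \beta=\max\Big\{0,\ \sup_{\eta\in\Gamma}\sum m_i\langle y_i,\eta\rangle\Big\}.
\end{equation}

\begin{defn}
A CAT(0) space $X$ has \emph{property (H)} if the inequality of Theorem \ref{introB} holds for all $Y$, $D_i$, $a_i$ as in that theorem and all $y_i\in X$. We abbreviate
$$m_i=a_i(H\cdot D_i),\qquad Q=\sum_{i<j}a_ia_j(D_i\cdot D_j)\,d(y_i,y_j)^2 .$$
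\end{defn}

Property (H) passes to closed convex subsets, since the nearest point projection onto such a subset does not increase distances. For cones it takes a more familiar form.

\begin{lemma}\label{coneform}
Assume that $C(\Gamma)$ has property (H). Let $Y$, $D_i$, $H$ be as in Theorem \ref{introB}, with $H^2>0$. Then all $\xi_i\in C(\Gamma)$ satisfy
$$H^2\sum_{i,j}(D_i\cdot D_j)\langle\xi_i,\xi_j\rangle\le\beta^2,\qquad \beta=\max\Big\{0,\ \sup_{\eta\in\Gamma}\sum_i(H\cdot D_i)\langle\xi_i,\eta\rangle\Big\}.$$
\end{lemma}

\begin{proof}
Put $y_i=\xi_i/a_i$. Since $m_i=a_i^2D_i^2+\sum_{j\ne i}a_ia_j(D_i\cdot D_j)$, we have
$$\sum m_i|y_i|^2-Q=\sum_{i,j}(D_i\cdot D_j)\langle\xi_i,\xi_j\rangle.$$
Now use \eqref{var} and $\sum m_i=H^2$.
\end{proof}

On a complex manifold we write $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$. Then $dd^c\log|z|^2$ is the Dirac measure on $\C$, and $df\wedge d^cf\ge0$ for every real function $f$.

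\section{Harmonic Maps into Buildings}

In this section we bound the energy of a suitable map from a Stein domain to a building by a quantity that only involves its boundary values.

Let $\Omega$ be a relatively compact open set with smooth boundary in a K\"ahler surface with K\"ahler form $\omega$, and let $X$ be a CAT(0) space. We use the following facts from \cite[Theorems 2.2, 2.3.2 and 2.4.6]{KS}.

A map $u\colon\Omega\to X$ of finite energy has a pull-back tensor, which does not depend on $\omega$ and whose trace is the energy density. Its part of type $(1,1)$ gives a nonnegative $(1,1)$-form $\Theta(u)$, which we normalize by $\Theta(f)=df\wedge d^cf$ for $X=\R$. Up to a universal factor, the energy of $u$ is $\int_\Omega\omega\wedge\Theta(u)$. If $f\colon X\to\R$ is $1$-Lipschitz, then $\Theta(f\circ u)\le\Theta(u)$.

For every Lipschitz map $v\colon\overline\Omega\to X$ there is a unique map of least energy with the same trace as $v$. Such a map is called \emph{harmonic}. It is locally Lipschitz. On a small ball its Lipschitz constant is at most $CE^{1/2}$, where $E$ is the energy on the ball of twice the radius and $C$ depends only on the geometry of that ball.

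The next theorem is \cite[Theorem 6.4]{GS} for locally finite buildings. For arbitrary buildings see \cite[Theorem 1.1 and Section 7]{BDM}.

\begin{theorem}[Gromov--Schoen, Breiner--Dees--Mese]\label{reg}
Let $u\colon\Omega\to X$ be a harmonic map to a Euclidean building. There is a closed set $S\subset\Omega$ of Hausdorff codimension at least two with the following properties.
\begin{enumerate}
\item Every point of $\Omega\setminus S$ has a neighborhood which $u$ maps into an apartment.
\item For every compact subdomain $\Omega_1\subset\Omega$ there are Lipschitz functions $0\le\psi_k\le1$ which vanish near $S\cap\Omega_1$, tend to $1$ pointwise on $\Omega_1\setminus S$, and satisfy $\int_{\Omega_1}|\nabla\psi_k|\,|\nabla\nabla u|\to0$.
\end{enumerate}
\end{theorem}

We need the Siu--Sampson formula in the following local form. The argument follows \cite[Section 7]{GS}.

\begin{prop}\label{bochner}
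Let $u\colon\Omega\to X$ be a harmonic map to a Euclidean building. Then $\int_\Omega dd^c\chi\wedge\Theta(u)\ge0$ for every smooth function $\chi\ge0$ with compact support in $\Omega$.
\end{prop}

\begin{proof}
Write $\Theta=\Theta(u)$. Near a point outside $S$, the map $u$ is given by harmonic functions $u_1,\dots,u_r$, and $\Theta=\sum du_a\wedge d^cu_a$. The forms $dd^cu_a$ are primitive, so their squares equal $-|dd^cu_a|^2dV$. With $q^2=\sum|dd^cu_a|^2$ we obtain on $\Omega\setminus S$
$$d\Theta=-\sum du_a\wedge dd^cu_a,\qquad d^c\Theta=-\sum d^cu_a\wedge dd^cu_a,\qquad dd^c\Theta=q^2\,dV.$$
Since $u$ is locally Lipschitz, on compact subsets of $\Omega$ we have $|\Theta|\le C$ and $|d\Theta|+|d^c\Theta|\le Cq$, and moreover $q\le C|\nabla\nabla u|$.

We first show that $q$ is locally square integrable on $\Omega$. Let $\chi_1$ be a test function, and take $\psi_k$ from Theorem \ref{reg} for a subdomain containing its support. By Stokes' theorem and the Cauchy--Schwarz inequality,
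$$I_k:=\int\chi_1^2\psi_k^2q^2\,dV=-\int d(\chi_1^2\psi_k^2)\wedge d^c\Theta\le C\int_{\Omega_1}|\nabla\psi_k|\,|\nabla\nabla u|+CI_k^{1/2}.$$
So the numbers $I_k$ are bounded, and Fatou's lemma gives the claim. In particular $d\Theta$ and $d^c\Theta$ are locally integrable.

The set $S\cap\supp\chi$ has three-dimensional Hausdorff measure zero. Hence there are cutoff functions $0\le\psi'_k\le1$ which vanish near this set, tend to $1$ almost everywhere, and satisfy $\int|\nabla\psi'_k|\to0$. Apply Stokes' theorem to $\psi_k'\,d^c\chi\wedge\Theta$ and let $k\to\infty$. This gives
$$\int_\Omega dd^c\chi\wedge\Theta=\int_{\Omega\setminus S}d^c\chi\wedge d\Theta=-\int_{\Omega\setminus S}d\chi\wedge d^c\Theta ,$$
where the second equality holds pointwise because $\Theta$ has type $(1,1)$. Finally, Stokes' theorem for $\chi\psi_k\,d^c\Theta$ gives
$$-\int\psi_k\,d\chi\wedge d^c\Theta=\int\chi\psi_kq^2\,dV+\int\chi\,d\psi_k\wedge d^c\Theta .$$
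The first term on the right is nonnegative and the second tends to zero.
\end{proof}

Now let $h$ be a smooth exhaustion function on a complex surface such that $\omega_0=dd^ch$ is K\"ahler. Let $T$ be a regular value of $h$ and $\Omega=\{h<T\}$. Choose a smooth convex function $P$ with $P=0$ on $(-\infty,T-1]$ and $P'=1$ on $[T-\frac12,\infty)$. The form
$$dd^cP(h)=P'(h)\,\omega_0+P''(h)\,dh\wedge d^ch$$
is nonnegative and vanishes where $h\le T-1$.

\begin{cor}\label{filling}
Let $X$ be a Euclidean building, $v\colon\overline\Omega\to X$ a Lipschitz map, and $\epsilon'>0$. There is a map $u\colon\Omega\to X$ of finite energy, with the same trace as $v$, such that
$$\int_\Omega\omega_0\wedge\Theta(u)\le\int_\Omega dd^cP(h)\wedge\Theta(v)+\epsilon'.$$
It is harmonic for $\omega_0$ on $\{h<T-1\}$, and its image lies in every closed ball containing the image of $v$.
\end{cor}

\begin{proof}
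For $0<\epsilon<1$ let $u$ be the harmonic map with the trace of $v$ for the K\"ahler form
$$\omega=\epsilon\,\omega_0+(1-\epsilon)\,dd^cP(h).$$
The function $P(t)-t$ is nonincreasing and equals a constant $c$ for $t\ge T-\frac12$. So $\chi=(1-\epsilon)(P(h)-h-c)$ is nonnegative with compact support in $\Omega$, and $\omega=\omega_0+dd^c\chi$. By Proposition \ref{bochner} and the minimality of $u$,
$$\int_\Omega\omega_0\wedge\Theta(u)\le\int_\Omega\omega\wedge\Theta(u)\le\int_\Omega\omega\wedge\Theta(v)\le\epsilon\int_\Omega\omega_0\wedge\Theta(v)+\int_\Omega dd^cP(h)\wedge\Theta(v).$$
Choosing $\epsilon$ small gives the inequality. On $\{h<T-1\}$ we have $\omega=\epsilon\omega_0$, so $u$ is harmonic for $\omega_0$ there. The last claim follows from the uniqueness of $u$, because the projection onto a ball does not increase energy.
\end{proof}

\section{The Nonlinear Hodge Index Theorem}

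We first treat buildings. The idea is to prescribe the value $y_i$ near $D_i$ on the boundary of a large Stein domain. The two sides of Corollary \ref{filling} then turn into the two sides of the desired inequality.

\begin{prop}\label{building}
Every Euclidean building $X$ has property (H).
\end{prop}

\begin{proof}
We may assume that $H$ is ample. Indeed, add a general very ample curve $D_0$ to $D=\sum D_i$, with coefficient $a_0>0$ and any point $y_0$. This makes $H$ ample and does not decrease the left hand side. The right hand side tends to $Q$ as $a_0\to0$.

Let $s_i$ be a section of $\mathcal O(D_i)$ defining $D_i$. By the $\partial\bar\partial$-lemma there are Hermitian metrics on these line bundles, with curvature forms $\alpha_i$, such that $\omega_0=\sum a_i\alpha_i$ is K\"ahler. After scaling the metrics we have $t_i=-\log|s_i|^2\ge0$. As currents,
\begin{equation}\label{PL}
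dd^ct_i=\alpha_i-[D_i].
\end{equation}
The function $h=\sum a_it_i$ is an exhaustion of $Y^\circ=Y\setminus D$ with $dd^ch=\omega_0$. Below, $T$ tends to infinity through regular values of $h$, and $\Omega=\{h<T\}$. Fix a closed ball $B\subset X$ of radius $R$ containing all $y_i$.

\smallskip
\emph{Step 1: The boundary values.} Around each point $p\in D_i\cap D_j$ with $i<j$ choose a coordinate bidisc $U_p=\{|z|,|w|<1\}$ in which $D_i=\{z=0\}$ and $D_j=\{w=0\}$. We require that the coordinates extend to a neighborhood of the closure, and that the closures are disjoint and meet no further component of $D$. On $\overline U_p$ the function $h+a_i\log|z|^2+a_j\log|w|^2$ is smooth.

Fix $\kappa>1$. Choose $0<\delta<\frac12$ and a smooth function $\lambda\colon\R\to[0,1]$ with $\lambda=0$ on $(-\infty,\delta]$, $\lambda=1$ on $[1-\delta,\infty)$, and $\int(\lambda')^2\le\kappa$. Let $\gamma_{ij}\colon[0,1]\to X$ be the geodesic from $y_i$ to $y_j$.

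For large $T$ we define $v$ on $\{h\ge T-2\}$ as follows. On $\overline U_p$ put
$$v=\gamma_{ij}(\ell),\qquad\ell=\lambda\big(-a_j\log|w|^2/T\big).$$
Outside the bidiscs, the set $\{h\ge T-2\}$ lies in small disjoint neighborhoods of the compact sets $D_i\setminus\bigcup U_p$. In the $i$th neighborhood we put $v=y_i$. The two definitions agree along $\partial U_p$. Near $|w|=1$ we have $\ell=0$, and near $|z|=1$ we have $-a_j\log|w|^2\ge T-O(1)$, so that $\ell=1$.

On $\{T-2\le h\le T-1\}$ we modify $v$ by contracting it along geodesics to the point $y_1$, and we put $v=y_1$ where $h\le T-2$. This gives a locally Lipschitz map $v\colon Y^\circ\to B$. The same estimates for $\ell$ show:
\begin{itemize}
\item[($*$)] If $K\subset Y$ is compact and meets no $D_j$ with $j\ne i$, then $v=y_i$ on $K\cap\{h\ge T-1\}$ for all large $T$.
\end{itemize}

\smallskip
\emph{Step 2: An upper bound.} On $\{h\ge T-1\}$ the form $\Theta(v)$ vanishes outside the bidiscs. In $U_p$ it equals $d(y_i,y_j)^2\,d\ell\wedge d^c\ell$. This form is pulled back from the $w$-disc and is supported where $\delta T\le-a_j\log|w|^2\le(1-\delta)T$.

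Fix such a $w$, with $T$ large. As a function of $z$, $P(h)$ vanishes near $|z|=1$ and differs from $-a_i\log|z|^2$ by a smooth function near $z=0$. Stokes' theorem gives
$$\int_{0<|z|<1}dd^cP(h)=a_i.$$
For $s=-\log|w|^2$, the image of the measure $ds\wedge d^cs$ under $s$ is Lebesgue measure. So the integral of $d\ell\wedge d^c\ell$ over the $w$-disc is $(a_j/T)\int(\lambda')^2$. All integrands are nonnegative, and $D_i\cap D_j$ consists of $D_i\cdot D_j$ points. Hence Fubini's theorem yields
$$\int_\Omega dd^cP(h)\wedge\Theta(v)\le\kappa Q/T.$$
By Corollary \ref{filling} with $\epsilon'=T^{-2}$ there is a map $u=u_T\colon\Omega\to B$ with the trace of $v$, harmonic for $\omega_0$ on $\{h<T-1\}$, such that
\begin{equation}\label{upper}
T\int_\Omega\omega_0\wedge\Theta(u)\le\kappa Q+1/T.
\end{equation}

\smallskip
\emph{Step 3: A lower bound.} Extend $u$ by $v$ outside $\Omega$. Fix $x_0\in Y^\circ$ and put $y=u_T(x_0)$, which depends on $T$. The function $\varphi=d(u,y)$ lies in $W^{1,2}_{\mathrm{loc}}(Y^\circ)$ and is bounded by $2R$. By \eqref{upper} the energy of $u$ tends to zero. Since $Y^\circ$ is connected, the interior Lipschitz estimate shows that $\varphi\to0$ locally uniformly on $Y^\circ$.

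Choose smooth functions $\zeta_i\colon Y\to[0,1]$, independent of $T$, with disjoint supports, such that $\supp\zeta_i$ meets no $D_j$ with $j\ne i$. We can do this so that $b_i=\int_{D_i}\zeta_i\,\omega_0$ is positive and as close as we like to $H\cdot D_i$. Put
$$\mu_i=(\zeta_i\alpha_i+d\zeta_i\wedge d^ct_i)\wedge\omega_0 .$$
This form is $O(1/|s_i|)$, so both $\mu_i$ and $t_i\mu_i$ are integrable on $Y$.

Let $f\in W^{1,2}_{\mathrm{loc}}(Y^\circ)$ be bounded, and equal to a constant $c$ on the part of $\supp\zeta_i$ close to $D_i$. Then $\zeta_if$ lies in $W^{1,2}(Y)$ and is smooth near $D$. Pairing \eqref{PL} with $\zeta_if\omega_0$ gives
\begin{equation}\label{green}
\int\zeta_i\,df\wedge d^ct_i\wedge\omega_0=c\,b_i-\int f\mu_i .
\end{equation}

We apply this twice. By ($*$), the function $\varphi$ equals $d(y_i,y)$ on $\supp\zeta_i\setminus\Omega$. So \eqref{green} and dominated convergence give
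$$\int_\Omega\zeta_i\,d\varphi\wedge d^ct_i\wedge\omega_0=b_i\,d(y_i,y)+o(1).$$
Next take $f=\min\{t_i,T/a_i\}$. Since $\Omega\subset\{t_i<T/a_i\}$, we obtain
$$\int_\Omega\zeta_i\,dt_i\wedge d^ct_i\wedge\omega_0\le b_iT/a_i+O(1).$$
The expression $df\wedge d^cf'\wedge\omega_0$ is symmetric and positive semidefinite in $df$ and $df'$. The Cauchy--Schwarz inequality and $d\varphi\wedge d^c\varphi\le\Theta(u)$ therefore yield
$$T\int_\Omega\zeta_i\,\omega_0\wedge\Theta(u)\ge a_ib_i\,d(y_i,y)^2-o(1).$$
We sum over $i$, use $\sum\zeta_i\le1$, and compare with \eqref{upper}. The result is
$$\sum m_i\,d(y_i,y)^2\le\kappa Q+4R^2\sum a_i(H\cdot D_i-b_i)+o(1).$$
The left hand side is at least the infimum over all $y\in X$. Now let $T\to\infty$, then $b_i\to H\cdot D_i$ and $\kappa\to1$.
\end{proof}

A two-dimensional complex is in general far from being a building. We get around this with the free construction of generalized polygons due to Tits \cite{Ti}, which is used in a similar way in \cite{BK}. Recall that a \emph{thick generalized $m$-gon} is a connected bipartite graph with all valences at least three, diameter $m$ and girth $2m$, where we count edges. With edges of length $\pi/m$ it is a spherical building, and the cone over it is a Euclidean building.

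\begin{lemma}\label{free}
Let $m\ge3$, and let $G$ be a finite connected bipartite graph with edges of length $\pi/m$ and girth at least $2\pi$. Then $G$ is a subgraph of a thick generalized $m$-gon $\Delta$ such that the functions $\min\{d_G,\pi-\pi/m\}$ and $\min\{d_\Delta,\pi-\pi/m\}$ agree on $G$.
\end{lemma}

\begin{proof}
We use two operations. The first attaches a new pendant edge to a vertex. The second joins two vertices, if their distance is exactly $m+1$ edges, by a new path with $m-1$ edges. Both keep the graph connected and bipartite, create no cycle with fewer than $2m$ edges, and preserve $\min\{d,\pi-\pi/m\}$ on the old points.

Perform these operations one at a time, in an order which treats every vertex and every pair of vertices infinitely often. Let $\Delta$ be the union. All its valences are at least three. Two vertices at distance $m+1$ in $\Delta$ would have this distance at all late stages and would have been joined. So the diameter is at most $m$. A path with $m$ edges and no backtracking is a geodesic. If we prolong it by one edge, the endpoints have distance $m-1$, which yields a cycle with $2m$ edges. Thus $\Delta$ is a thick generalized $m$-gon.
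\end{proof}

\begin{cor}\label{graphcone}
If $\Gamma$ is a finite metric graph of girth at least $2\pi$, then $C(\Gamma)$ has property (H).
\end{cor}

\begin{proof}
Joining the components of $\Gamma$ by long edges without creating cycles embeds $C(\Gamma)$ as a convex subset of a larger cone. So we may assume that $\Gamma$ is connected.

Replace each edge, of length $\theta$ say, by a path with $2\lceil m\theta/2\pi\rceil$ edges of length $\pi/m$. The resulting graph $G_m$ is bipartite and has girth at least $2\pi$. The edgewise linear map $\Gamma\to G_m$ is bi-Lipschitz, with constant tending to $1$. Let $G_m\subset\Delta_m$ be as in Lemma \ref{free}. We obtain maps $f_m\colon C(\Gamma)\to C(\Delta_m)$ which preserve the apex and satisfy $d(f_mx,f_mx')\to d(x,x')$ for all $x,x'$.

The ultralimit $X$ of the pointed spaces $C(\Delta_m)$ is a CAT(0) space \cite[II.3.10]{BrH}. The $f_m$ embed $C(\Gamma)$ isometrically in $X$, hence as a closed convex subset. Let $y_i\in C(\Gamma)$ be given. By Proposition \ref{building} there are points $z_m\in C(\Delta_m)$, at bounded distance from the apex, with
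$$\sum_i m_i\,d(f_my_i,z_m)^2\le Q+o(1).$$
Their limit $z\in X$ satisfies $\sum m_i\,d(y_i,z)^2\le Q$, and so does the projection of $z$ to $C(\Gamma)$.
\end{proof}

\begin{theorem}\label{hodge}
Euclidean buildings and locally finite piecewise Euclidean CAT(0) complexes of dimension at most two have property (H).
\end{theorem}

\begin{proof}
Buildings were treated in Proposition \ref{building}. Let $X$ be such a complex, and let $y$ minimize $\sum m_i\,d(y_i,y)^2$. The tangent cone at $y$ is $C(\Gamma)$ for a finite graph $\Gamma$ of girth at least $2\pi$. Let $y_i'\in C(\Gamma)$ be the point of length $d(y,y_i)$ in the direction of $y_i$.

By the CAT(0) inequality, $d(y'_i,y'_j)\le d(y_i,y_j)$. By the first variation formula, $\sum m_i\langle y'_i,\eta\rangle\le0$ for all $\eta\in\Gamma$. So \eqref{var} shows that passing from the $y_i$ to the $y_i'$ leaves the left hand side of the inequality unchanged, while the right hand side does not increase. We conclude by Corollary \ref{graphcone}.
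\end{proof}

\section{Curvature in Codimension Two}

Let $\Sigma$ be a smooth projective fan in $N_\R$, with complex toric variety $X_\Sigma$. For a ray $\rho$ we denote by $v_\rho$ its primitive generator and by $D_\rho$ its divisor. For a cone $\sigma$ we denote by $V(\sigma)$ its orbit closure. A subfan $F\subset\Sigma$ is \emph{full} if it contains every cone of $\Sigma$ whose rays all belong to $F$. After a subdivision, every tropical fan surface is a full subfan of such a fan. To see this, choose $\Sigma$ so that every cone of $F$ is a union of cones of $\Sigma$, and pass to the barycentric subdivision.

A tropical fan surface $F\subset\Sigma$ defines a class $[F]\in H_4(X_\Sigma,\R)$, see \cite{FS}. It is characterized by $V(\sigma)\cdot[F]=\mult(\sigma)$ for all two-dimensional cones $\sigma\in\Sigma$, where $\mult(\sigma)=0$ for $\sigma\notin F$. If $F=\Trop(Z)$ for a complex surface $Z$ in the torus, then $[F]$ is the class of the closure of $Z$ \cite{ST,KP}.

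\begin{theorem}\label{limit}
Let $F$ be a tropical fan surface which is a full subfan of $\Sigma$. Assume that $[F]$ is a limit of positive multiples of classes of irreducible surfaces in $X_\Sigma$. Then $F$ satisfies the curvature condition for every scalar product.
\end{theorem}

\begin{proof}
Assume that the condition fails. Then $\Gamma=\Gamma(F)$ has girth at least $2\pi$. By Farkas' lemma there are real numbers $\delta_\sigma$ such that $\sum\nu_\sigma\delta_\sigma<0$, while the sum of the $\delta_\sigma$ along every cycle of length $2\pi$ is nonnegative. Let $\Gamma_t$ be the graph $\Gamma$ with edge lengths $\theta_\sigma+t\delta_\sigma$. For small $t>0$ these lengths lie in $(0,\pi)$ and $\Gamma_t$ has girth at least $2\pi$. By Corollary \ref{graphcone}, $C(\Gamma_t)$ has property (H). We will show that deforming $\Gamma$ to $\Gamma_t$ raises the left hand side of Lemma \ref{coneform} to first order, but the right hand side only to second order.

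Let $\mathcal V$ be the set of rays of $F$. For $\rho\in\mathcal V$ let $\xi_\rho\in C(\Gamma_t)$ be the point of length $|v_\rho|$ over the vertex $\rho$. Let $\Phi\colon F\to C(\Gamma_t)$ be the map which is linear on each cone and sends $v_\rho$ to $\xi_\rho$. We identify $\Gamma_t$ with $\Gamma\subset N_\R$, linearly on each edge. There is a constant $c_1>0$ such that, for small $t$,
\begin{equation}\label{compare}
\langle\Phi(x),\eta\rangle\le(x,\eta)+c_1t|x|\qquad\text{for all }x\in F,\ \eta\in\Gamma.
\end{equation}
For $t=0$ this holds because the distance on the sphere is at most $\min\{d_\Gamma,\pi\}$. For $t>0$, the length of $\Phi(x)$ changes by a factor $1+O(t)$, while its direction and the function $\min\{d,\pi\}$ change by $O(t)$. All these estimates are uniform.

Consider the cohomology classes
$$\Lambda=\sum_{\rho\in\mathcal V}v_\rho\otimes D_\rho,\qquad L=\sum_{\rho\in\mathcal V}|v_\rho|\,D_\rho,\qquad q_t=\sum_{\rho,\rho'\in\mathcal V}\langle\xi_\rho,\xi_{\rho'}\rangle\,D_\rho\cdot D_{\rho'},$$
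the first of which has coefficients in $N_\R$. A divisor $D_\rho$ with $\rho\notin\mathcal V$ is linearly equivalent to a combination of the other toric divisors, so $D_\rho\cdot[F]=0$. The sum of $v_\rho\otimes D_\rho$ over all rays of $\Sigma$ vanishes. Hence $\Lambda\cdot[F]=0$.

By fullness, only equal or adjacent rays of $F$ contribute to $q_t$. For those we have $\langle\xi_\rho,\xi_{\rho'}\rangle=(v_\rho,v_{\rho'})$ at $t=0$, so $\Lambda\cdot[F]=0$ implies $q_0\cdot[F]=0$. The cones $\sigma=\rho+\rho'$ are unimodular, so $\nu_\sigma=\mult(\sigma)|v_\rho||v_{\rho'}|\sin\theta_\sigma$. It follows that
\begin{equation}\label{gain}
\begin{aligned}
q_t\cdot[F]&=2\sum_{\sigma=\rho+\rho'}\mult(\sigma)|v_\rho||v_{\rho'}|\big(\cos(\theta_\sigma+t\delta_\sigma)-\cos\theta_\sigma\big)\\
&=-2t\sum_\sigma\nu_\sigma\delta_\sigma+O(t^2)\ \ge\ c_2t
\end{aligned}
\end{equation}
for some $c_2>0$ and all small $t>0$.

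Fix an ample divisor $A$ such that $A-\sum_{\mathcal V}D_\rho$ is very ample. We claim that the class $z$ of every irreducible surface $Z\subset X_\Sigma$ which lies in no $D_\rho$ with $\rho\in\mathcal V$ satisfies
\begin{equation}\label{closed}
(A^2\cdot z)\,(q_t\cdot z)\le\big(|A\cdot\Lambda\cdot z|+c_1t\,A\cdot L\cdot z\big)^2 .
\end{equation}
Choose $A'\in|A-\sum_{\mathcal V}D_\rho|$ not containing $Z$. Let $f\colon Y\to Z$ be a resolution on which $H=f^*(A'+\sum_{\mathcal V}D_\rho)$ has simple normal crossing support, with components $E_k$. Then $H$ is nef and $H^2=A^2\cdot z>0$. Write $f^*D_\rho=\sum_kc_{k\rho}E_k$ and put $x_k=\sum_{\rho\in\mathcal V}c_{k\rho}v_\rho$.

For each point of $Y$, the rays $\rho\in\mathcal V$ such that $D_\rho$ contains its image span a cone of $\Sigma$. By fullness this cone belongs to $F$. So $x_k\in F$, and whenever $E_k$ meets $E_l$ (including $k=l$) we can compute in one flat sector:
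$$\langle\Phi(x_k),\Phi(x_l)\rangle=\sum_{\rho,\rho'}c_{k\rho}c_{l\rho'}\langle\xi_\rho,\xi_{\rho'}\rangle .$$
Therefore $\sum_{k,l}(E_k\cdot E_l)\langle\Phi(x_k),\Phi(x_l)\rangle=q_t\cdot z$. Since $H\cdot E_k\ge0$ and $|x_k|\le\sum c_{k\rho}|v_\rho|$, the estimate \eqref{compare} gives
$$\sum_k(H\cdot E_k)\langle\Phi(x_k),\eta\rangle\le|A\cdot\Lambda\cdot z|+c_1t\,A\cdot L\cdot z\qquad\text{for all }\eta\in\Gamma_t.$$
Now \eqref{closed} follows from Lemma \ref{coneform}.

Next we check that the surfaces approximating $[F]$ eventually lie in no $D_\rho$ with $\rho\in\mathcal V$. By the balancing condition, $\Gamma$ has no vertex of valence one. So some maximal cone $\sigma\in F$ does not contain $\rho$. By fullness, $\sigma+\rho$ is not a cone of $\Sigma$, hence $V(\sigma)\cap D_\rho=\emptyset$. Thus $V(\sigma)\cdot[Z]=0$ for every $Z\subset D_\rho$, whereas $V(\sigma)\cdot[F]>0$.

The inequality \eqref{closed} is homogeneous and closed in $z$, so it holds for $z=[F]$. The class $A^2$ is a combination of all $V(\sigma)$, $\dim\sigma=2$, with positive coefficients, so $A^2\cdot[F]>0$. With \eqref{gain} and $\Lambda\cdot[F]=0$ we arrive at
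$$c_2t\,(A^2\cdot[F])\le c_1^2t^2\,(A\cdot L\cdot[F])^2$$
for all small $t>0$. This is a contradiction.
\end{proof}

\begin{cor}\label{maincor}
Let $Z$ be a subvariety of a torus over an algebraically closed valued field of residue characteristic zero, and let $\tau$ be a cell of codimension two of $\Trop(Z)$. Then the tropical fan surface $F$ transversal to $\tau$ satisfies the curvature condition for every scalar product.
\end{cor}

\begin{proof}
Extending the field changes neither $\Trop(Z)$ nor its multiplicities, so we may assume that the value group is $\R$. Let $w$ be a general point of $\tau$. The initial degeneration $\inom_wZ$ is defined over the residue field, and its tropical variety is the star of $\tau$; see \cite[Lemma 3.3.6 and Section 3.4]{MS}. Since $w$ is general, $\inom_wZ$ is invariant under the subtorus corresponding to the directions parallel to $\tau$. The quotient is a scheme of pure dimension two. As a weighted fan, $F$ is therefore a positive combination of the tropical varieties $F_a$ of its irreducible components, taken with respect to the trivial valuation.

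Each component is defined over a finitely generated field of characteristic zero, which embeds in $\C$. So $F_a$ is the tropical variety of a complex surface, and it satisfies the curvature condition by Theorem \ref{limit}. If $\Gamma(F)$ has no cycle shorter than $2\pi$, then neither do the subgraphs $\Gamma(F_a)$. In that case the density of each $F_a$ is a positive combination of cycles of length $2\pi$, and so is the density of $F$.
\end{proof}

\section{Examples}

We now compare the curvature condition with generic tropical varieties and with linear spaces, and then apply Theorem \ref{hodge} to configurations of curves.

\begin{ex}
Let $I\subset\C[x_1,\dots,x_n]$ be a graded ideal whose quotient has dimension $m$, with $3\le m<n$. By \cite{RS1}, its generic tropical variety is the set $\Wc_n^m$ of all vectors whose minimal coordinate occurs at least $n-m+1$ times. A cone of codimension two is given by a set of $s=n-m+3$ minimal coordinates. For the standard scalar product, its link is the complete graph on $s$ vertices with edges of length $\arccos(-1/(s-1))<2\pi/3$. So every triangle is a cycle of length less than $2\pi$, and the first alternative of Theorem \ref{introA} holds at every such cone. By the theorem, special coordinates can raise the girth at most to $2\pi$.
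\end{ex}

\begin{ex}\label{steiner}
Let $M$ be a simple matroid of rank three on $n$ points in which every line has exactly $k\ge3$ points. Its Bergman fan lies in $\R^n/\R(1,\dots,1)$. The rays are spanned by the indicator vectors of the points and of the lines, and the maximal cones correspond to incidences \cite{AK}. For the standard scalar product all edges of the link have the same length $\theta$, where
$$\cos^2\theta=\frac{n-k}{k(n-1)}.$$
The girth is $6\theta$, and it exceeds $2\pi$ if and only if $(4-k)n<3k$.

For $k=3$ and $n=9$ the girth is exactly $2\pi$. This matroid is realized over $\C$ by the inflection points of a smooth plane cubic. So the constant $2\pi$ is sharp, and the second alternative of Theorem \ref{introA} occurs for a fan which is not a union of linear planes.

For $k\ge4$, and for the Fano plane, the curvature condition fails. This includes the projective planes over all finite fields, which are realizable in positive characteristic. Lifting a realization to a field of mixed characteristic gives a tropical plane which has the Bergman fan as the star of a vertex. So Theorem \ref{introA} fails in every positive residue characteristic.

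Bergman fans are full subfans of the permutohedral fan. By Theorem \ref{limit}, the fans in the last paragraph are not limits of multiples of classes of irreducible complex surfaces, although they satisfy the Hodge index theorem \cite{AHK}. The question which matroid classes are such limits goes back to Huh \cite{Hu1,Hu2}.
\end{ex}

In the next statement the dual graph has one edge for each intersection point, and the girth counts edges.

\begin{prop}\label{girth}
Let $D=\sum D_i$ be a simple normal crossing divisor on a smooth complex projective surface. Assume that its dual graph has valences $k_i\ge2$ and girth at least $g\ge5$. Then $D_i^2\le-k_i\cos(2\pi/g)$ for some $i$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the dual graph with edges of length $\theta=2\pi/g$, and let $y_i\in C(\Gamma)$ be the point of length one over the $i$th vertex. For $\eta\in\Gamma$ the function $f=\langle\cdot,\eta\rangle$ is the negative of a Busemann function, so it is concave.

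If $j$ and $l$ are distinct neighbors of $i$, the midpoint of $y_j$ and $y_l$ is $(\cos\theta)\,y_i$. Hence $f(y_j)+f(y_l)\le2\cos\theta\,f(y_i)$. Averaging over the pairs of neighbors gives $\sum_{j\sim i}f(y_j)\le k_i\cos\theta\,f(y_i)$. Summing over $i$ gives $\sum k_if(y_i)\le0$. By \eqref{var},
$$\inf_y\sum k_i\,d(y_i,y)^2=\sum k_i.$$

Suppose that the claim is false. Then there is $c>1-\cos\theta$ with $D\cdot D_i=D_i^2+k_i\ge ck_i$ for all $i$. In particular $H=D$ is nef. The graph has $\frac12\sum k_i$ edges, and each contributes $2(1-\cos\theta)$ to $Q$. So Corollary \ref{graphcone} yields $c\sum k_i\le(1-\cos\theta)\sum k_i$, a contradiction.
\end{proof}

Equality holds for the hexagon of $(-1)$-curves on the del Pezzo surface of degree six. There are $6$-regular graphs of arbitrarily large girth whose second eigenvalue is less than $5$ \cite{LPS}. The classical Hodge index theorem allows all of them as dual graphs of curves of self-intersection $-5$, but Proposition \ref{girth} excludes those of girth at least $11$. The proposition fails in characteristic two, where a K3 surface contains $42$ curves of self-intersection $-2$ whose dual graph is $5$-regular of girth six \cite{DK}.

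\begin{ex}\label{lines}
Consider $n$ lines in the complex projective plane. Let $k_p$ be the number of lines through an intersection point $p$, and assume $k_p\le2n/3$ for all $p$. Blow up all these points, and let $H$ be the total transform of the arrangement. It has degree $n$ on the strict transforms of the lines and degree zero on the exceptional curves.

Let $\Gamma$ be the incidence graph, with edges of length $\pi/3$. Give each line $\ell$ the point $\xi_\ell\in C(\Gamma)$ of length $1$ over its vertex, and each $p$ the point $\xi_p$ of length $k_p/2$. If $\eta$ lies on the edge from a line to $p$, at distance $s$ from that line, then
$$\sum_\ell\langle\xi_\ell,\eta\rangle=\cos s+(k_p-1)\cos(2\pi/3-s)+(n-k_p)\cos(2\pi/3+s).$$
This sinusoid is nonpositive at $s=0$ and at $s=\pi/3$, hence in between. So $\beta=0$ in Lemma \ref{coneform}, which now reads
$$n+\sum_p\Big(\frac{k_p^2}{4}-k_p\Big)\le0 .$$
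This is the strong form of Hirzebruch's inequality due to Langer and Bojanowski; see \cite{La,Po}.
\end{ex}

\begin{rem}
Our results give necessary conditions only. We do not know whether the inequalities of Theorem \ref{introB} suffice to characterize the limits of surface classes in toric varieties. We also do not know whether every CAT(0) space has property (H).
\end{rem}

\end{document}
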